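# The Kesten–Stigum bound is not the threshold for five or more communities, at any degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Decelle, Krzakala, Moore and Zdeborová predicted that, in the sparse stochastic block model with $q\ge5$ communities, weak recovery is information-theoretically possible strictly below the Kesten–Stigum bound. We prove this for every $q\ge5$ along the whole Kesten–Stigum line, in both the assortative and the disassortative case. We also prove the gap predicted by Ricci-Tersenghi, Semerjian and Zdeborová for four disassortative communities, up to their conjectured critical degree $22.269\ldots$. For general block models we give a sufficient condition for a gap, in terms of a cubic form that does not involve the degree. The proof converts a second-order instability of the tree recursion into a lower bound on the likelihood ratio of the graph.

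## 1. Introduction

### 1.1 The model

Let $\pi$ be a positive probability vector on $[q]$, with $q\ge2$. Let $\psi:[q]^2\to[0,\infty)$ be symmetric, with $\sum_j\pi_j\psi(i,j)=1$ for all $i$. Give $n$ vertices independent labels $\sigma_v\sim\pi$, and join each pair $uv$ independently with probability $d\,\psi(\sigma_u,\sigma_v)/n$. Call the graph $G$ and the joint law $\mathbb P$. Let $\mathbb Q$ be the Erdős–Rényi law $G(n,d/n)$. All parameters are fixed as $n\to\infty$.

For labellings $\sigma,\tau$, put $R_{ij}=\frac1n\#\{v:\sigma_v=i,\tau_v=j\}$, with row sums $R_{i\cdot}$ and column sums $R_{\cdot j}$. Following [BMNN], define
$$\operatorname{ov}(\sigma,\tau)=\max_{\Gamma\in S_q}\sum_i\big(R_{i\Gamma(i)}-R_{i\cdot}R_{\cdot\Gamma(i)}\big).$$
We call the model **solvable** at degree $d$ if both of the following hold.

* *Weak recovery:* there are $\gamma>0$ and a randomized estimator $\tau(G)$ with $\mathbb P(\operatorname{ov}(\sigma,\tau)\ge\gamma)\to1$.
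* *Detection:* some test based on $G$ distinguishes $\mathbb P$ from $\mathbb Q$ with both error probabilities tending to $0$.

The **symmetric model** has uniform $\pi$ and $\psi(i,j)=1-\lambda+q\lambda\mathbf 1_{i=j}$, where $-\frac1{q-1}\le\lambda<1$. It is *assortative* if $\lambda>0$ and *disassortative* if $\lambda<0$. The Kesten–Stigum (KS) line is $d\lambda^2=1$.

### 1.2 The problem and previous results

Decelle et al. [DKMZ] predicted that for $q\ge5$ the information-theoretic threshold lies strictly below the KS line. Ricci-Tersenghi, Semerjian and Zdeborová [RSZ] predicted the same in two further cases:

* $q=4$, $\lambda<0$, and $d<d^*:=\big((18+\sqrt{226})/7\big)^2\approx22.269$;
* two communities, the smaller of relative size below $\frac12-\frac1{\sqrt{12}}$, at any degree.

The predictions for the symmetric model are stated as conjectures in [MSS1, §1]. The best previous results that I know of are the following.

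**Above the line.** Efficient weak recovery is possible when $d\lambda^2>1$ [Mas, MNS2, BLM, AS].

**Tightness for $q\le4$.** Weak recovery is impossible when $d\lambda^2\le1$ for $q=2$ [MNS1], and for $q=3,4$ at large degree [MSS1]. Two 2026 preprints [O1, O2] prove non-reconstruction on Poisson trees when $d\lambda^2\le1$ at all degrees, for $q=3$ and for $q=4$, $\lambda>0$. By [MSS1], non-reconstruction on the Poisson tree rules out weak recovery in the graph.

**Crossing the line.** Banks, Moore, Neeman and Netrapalli [BMNN] and Abbe and Sandon [AS] crossed the KS line in parts of the parameter range by first-moment arguments. The bound of [BMNN] does so for $q\ge5$ and sufficiently negative $\lambda$, and for $q\ge11$ and some positive $\lambda$. The sharper bound of [AS] also does so for $q=4$ and strongly negative $\lambda$. Crossing is also known for sufficiently unbalanced communities [NN].

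**Variational formulas.** For $\lambda<0$, the threshold is given by an infinite-dimensional optimization problem [CKPZ], which is hard to compare with the KS line. The interpolation argument behind it fails for $\lambda>0$; see the discussion in [MSS2]. In the large-degree limit one can instead use Gaussian models [DAM, LM]. The critical size $\frac12-\frac1{\sqrt{12}}$ appears there.

**Trees.** Reconstruction below the KS line is known on trees for $q\ge5$ [Sly, MSS1], and for $q=4$, $\lambda<0$, $d<d^*$ [MSS1]. Liu, Jammalamadaka and Ning [LJN] proved it for a model with two classes of mutations. These results do not imply recovery in the graph, because in the tree problem the true labels on a distant boundary are revealed.

### 1.3 New results

**Theorem 1.** Consider the symmetric model.

**(a)** For every $q\ge5$ and $\bar\lambda<1$ there is $\delta>0$ such that the model is solvable whenever
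$$-\tfrac1{q-1}\le\lambda\le\bar\lambda\quad\text{and}\quad d\lambda^2\ge1-\delta .$$

**(b)** Let $q=4$ and $\lambda^*=(d^*)^{-1/2}=(18-\sqrt{226})/14$. For every $\lambda_0\in(\lambda^*,\frac13]$ there is $\delta>0$ such that the model is solvable whenever $-\frac13\le\lambda\le-\lambda_0$ and $d\lambda^2\ge1-\delta$.

In particular, for every $q\ge5$ and **every** $d>1$, there is an interval of $\lambda>0$ with $d\lambda^2<1$ on which the model is solvable. Part (b) covers the entire portion $9\le d<d^*$ of the disassortative KS line, which begins at $d=9$.

Together with the tightness results above, Theorem 1 completes the classification in the assortative case. For each $0<\lambda<1$, the weak recovery threshold equals $\lambda^{-2}$ if and only if $q\le4$. Our proofs do not use [O1, O2].

Part (a) is a case of a general criterion. Write $\langle f,g\rangle=\sum_i\pi_if(i)g(i)$, with norm $|f|$. Let $V=\{f:\langle f,1\rangle=0\}$, and let $\Pi$ be the orthogonal projection onto $V$. Define a self-adjoint operator on $V$ by
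$$(\Lambda f)(i)=\sum_j\pi_j\psi(i,j)f(j).$$
Let $\ell$ be its operator norm. We assume $0<\ell<1$ and set $d_{\rm KS}=\ell^{-2}$.

We identify a self-adjoint operator $X$ on $V$ with its kernel, defined by $(Xf)(i)=\sum_j\pi_jX(i,j)f(j)$ and $X1=0$. Thus $f\otimes f$ has kernel $f(i)f(j)$. For operators, $\langle X,X'\rangle=\operatorname{tr}XX'$ and $|X|^2=\operatorname{tr}X^2$. Define
$$\mathcal E=\{X=X^*:\Lambda X\Lambda=\ell^2X\},\qquad C(X)=\frac16\Big(\sum_{i,j}\pi_i\pi_jX(i,j)^3-2\operatorname{tr}X^3\Big).$$

**Theorem 2.** Suppose that $C(H)>0$ for some positive semidefinite $H\in\mathcal E$. Then there is $\delta>0$ such that the model is solvable for all $d\ge(1-\delta)d_{\rm KS}$.

Moreover, let $\bar\ell\in[\ell,1)$ be such that every product of two eigenvalues of $\Lambda$ either equals $\ell^2$ or is at most $\bar\ell\ell^2$. Then $\delta$ can be chosen to depend only on $\pi$, $H$ and $\bar\ell$.

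**Corollary 3.** In each of the following cases, the model is solvable at degrees strictly below $d_{\rm KS}$.

1. $\psi(i,j)=1-\lambda+\lambda\mathbf 1_{i=j}/\pi_i$ and $\sum_i\pi_i^{-1}>5q-4$. This includes every $\pi$ when $q\ge5$, and every non-uniform $\pi$ when $q=4$.
2. $q=2$ and $\min_i\pi_i<\frac12-\frac1{\sqrt{12}}$.
3. The channel is that of [LJN] with $r\ge4$. That is, there are two categories of $r$ equally likely labels, $\psi$ depends only on whether two labels or their categories agree, and the within-category eigenvalue has modulus $\ell$.

*Proof of Corollary 3 and Theorem 1(a) from Theorem 2.* In case 1, $\Lambda=\lambda I$. The identity $I$ has kernel $\mathbf 1_{i=j}/\pi_i-1$, so
$$6C(I)=\Big(\sum_i\pi_i^{-1}-3q+2\Big)-2(q-1)=\sum_i\pi_i^{-1}-5q+4 .$$
For uniform $\pi$ this is $(q-1)(q-4)$. The uniformity in Theorem 2 then gives Theorem 1(a).

Every two-community model has the form in case 1, and the condition becomes $\pi_1\pi_2<1/6$. This is case 2.

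In case 3, let $H$ be the projection onto functions with mean zero in each category. Its kernel is $2(r\mathbf 1_{i=j}-1)$ within a category and $0$ across categories. Hence $6C(H)=4(r-1)(r-2)-4(r-1)=4(r-1)(r-3)>0$. ∎

These results are information-theoretic. We do not address the prediction that recovery below the KS line is computationally hard.

### 1.4 Method

We start from the idea of [LJN], which builds on [BCMR, Sly]. One expands the recursion for posterior moments to second order and treats it as a finite-dimensional dynamical system. A positive quadratic term can then overcome a linear term that is slightly contracting.

We apply this idea to a different experiment. No boundary is revealed. Instead, each vertex receives side information of strength $\varepsilon$. We show that the quadratic term amplifies it to a level *independent of $\varepsilon$*, throughout a window of relative width $\varepsilon^{3/4}$ below $d_{\rm KS}$. Integrating over this window gives relative entropy of order at least $\varepsilon^{3/4}n$ between the two graph laws. The side information accounts for only $O(\varepsilon n)$ of it, so the rest comes from the graph.

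Integrating the performance of a local estimator is in the spirit of the area theorem of coding theory [MMU] and of [DAM]. Differentiation in $d$ is also used in [CKPZ, MSS2]. Abrupt amplification of side information was predicted in [ZMZ], and general non-rigorous moment expansions appear in [RSZ].

## 2. Trees with side information

Fix a nonzero positive semidefinite operator $H$ on $V$. An **$\varepsilon$-seed** is a finitely supported random $Y\in V$ with
$$1+Y\ge0,\qquad \mathbb EY=0,\qquad \mathbb E\,Y\otimes Y=\varepsilon H .$$
Seeds exist for all small $\varepsilon$. Write $H=\sum_\alpha h_\alpha f_\alpha\otimes f_\alpha$ with $h_\alpha\ge0$ and $\|f_\alpha\|_\infty\le1$. Let $Y=\pm f_\alpha$ with probability $\varepsilon h_\alpha/2$ each, and let $Y=0$ otherwise.

We couple a seed to a label by $\mathbb P(\sigma=i,Y=y)=\pi_i(1+y(i))\mathbb P(Y=y)$. Then $1+Y$ is the posterior density of $\sigma$ relative to $\pi$, and the mutual information satisfies
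$$I(\sigma;Y)=\mathbb E\langle1+Y,\log(1+Y)\rangle\le\mathbb E|Y|^2=\varepsilon\operatorname{tr}H. \tag{1}$$

Take a Galton–Watson tree with Poisson($d$) offspring. The root label has law $\pi$, and a child of a vertex labelled $i$ has label $j$ with probability $\pi_j\psi(i,j)$. Give each vertex a seed, independently given the labels.

Let $1+m_k$ be the posterior density of the root label, given the tree and the seeds up to depth $k\in\{0,1,\dots,\infty\}$. Then $(m_k)$ is a bounded, centred, $V$-valued martingale that converges to $m_\infty$. Put
$$Q_k=\mathbb E\,m_k\otimes m_k,\qquad x_k=\operatorname{tr}Q_k .$$
We have $Q_0=\varepsilon H$, and $Q_k$ increases in the positive semidefinite order.

**Definition.** The model **escapes**, with constants $c,\varepsilon_0>0$, if for each $0<\varepsilon\le\varepsilon_0$ there is an $\varepsilon$-seed with the following property. For every $d\in[(1-\varepsilon^{3/4})d_{\rm KS},\,d_{\rm KS}]$ there is a finite $k$ with
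$$d_{\rm KS}\operatorname{tr}(\Lambda Q_k\Lambda Q_k)\ge c. \tag{2}$$

## 3. Escape implies solvability below the KS bound

**Proposition 4.** If the model escapes, then it is solvable for all $d\ge(1-\delta)d_{\rm KS}$. Here $\delta>0$ depends only on $\pi$, $\operatorname{tr}H$, $c$ and $\varepsilon_0$.

*Proof.* Put $M=1/\min_i\pi_i$, so that $\psi\le M$ and $M\ge2$. Put $p=d/n$, and take $n$ large enough that $pM\le\frac12$. Give every vertex of $G$ an $\varepsilon$-seed, and call the collection $\mathbf Y$. Define
$$L(G)=\frac{\mathbb P(G)}{\mathbb Q(G)},\qquad D_n(d)=\mathbb E\log L(G),\qquad D_n^\varepsilon(d)=\mathbb E\log\frac{\mathbb P(G\mid\mathbf Y)}{\mathbb Q(G)},$$
with expectations under $\mathbb P$. Both $D_n$ and $D_n^\varepsilon$ are nonnegative. By data processing and (1),
$$D^\varepsilon_n(d)-D_n(d)=I(G;\mathbf Y)\le I(\sigma;\mathbf Y)\le n\varepsilon\operatorname{tr}H. \tag{3}$$

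**Step 1: the derivative in $d$.** Temporarily give each pair of vertices its own parameter $p$, in both $\mathbb P$ and $\mathbb Q$, and vary only that of the pair $\{1,2\}$. Let $\mathcal R$ consist of $\mathbf Y$ and the status of all other pairs. Put $z=\mathbb E[\psi(\sigma_1,\sigma_2)\mid\mathcal R]\in[0,M]$.

The law of $(\mathcal R,z)$ does not depend on the parameter being varied. Given $\mathcal R$, the edge $\{1,2\}$ is present with probability $pz$. By the chain rule, $D_n^\varepsilon$ is a constant plus the expectation of
$$pz\log z+(1-pz)\log w,\qquad w=\frac{1-pz}{1-p}.$$
The derivative of this expression in $p$ is
$$z\log\frac zw-z+w\ \ge\ \frac{(z-w)^2}{2\max(z,w)}\ \ge\ \frac{(z-1)^2}{2M}.$$
The first inequality is Taylor's theorem. The second uses $z-w=(z-1)/(1-p)$ and $w\le2$. Summing over all pairs gives
$$\partial_dD_n^\varepsilon(d)\ge\frac{n-1}{4M}\,\mathbb E(z-1)^2. \tag{4}$$
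The same computation without seeds shows that $D_n$ is nondecreasing.

**Step 2: a local estimator.** Fix $k<\infty$. Consider the depth-$k$ neighbourhoods of vertices $1$ and $2$, with their labels and seeds, ignoring the pair $\{1,2\}$. They converge in total variation to two independent copies of the depth-$k$ tree of Section 2. This is the standard branching-process approximation [BJR, BLM].

If the neighbourhoods are disjoint trees, compute their tree posteriors $1+m$ and $1+m'$, and put $g=\langle m,\Lambda m'\rangle$. Otherwise put $g=0$. Since $g$ is a bounded function of $\mathcal R$,
$$\mathbb E(z-1)^2\ge2\,\mathbb E[(\psi(\sigma_1,\sigma_2)-1)g]-\mathbb Eg^2 .$$
On two independent trees, $g$ is exactly the conditional mean of $\psi(\sigma_1,\sigma_2)-1$ given the observations. Therefore
$$\liminf_n\mathbb E(z-1)^2\ge\operatorname{tr}(\Lambda Q_k\Lambda Q_k). \tag{5}$$

**Step 3: integration.** Let $d_1=(1-\frac12\varepsilon^{3/4})d_{\rm KS}$. Integrate (4) from $(1-\varepsilon^{3/4})d_{\rm KS}$ to $d_1$. By Fatou's lemma, (5), (2) and (3),
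$$\liminf_n\frac{D_n(d_1)}n\ge\frac{c\,\varepsilon^{3/4}}{8M}-\varepsilon\operatorname{tr}H .$$
Fix $\varepsilon\le\varepsilon_0$ small enough that the right side is positive, and set $\delta=\frac12\varepsilon^{3/4}$.

From now on fix $d\ge d_1$. By monotonicity there is $\beta>0$ such that $D_n(d)\ge2\beta n$ for all large $n$. The seeds play no further role.

**Step 4: detection.** Generate the edges from the labels and independent uniform variables $U_{uv}$. Then $G$ is a function of the independent variables $\zeta_v=(\sigma_v,(U_{uv})_{u<v})$. Let $L_v$ be the likelihood ratio of the marginal laws of $G-v$. It does not depend on $\zeta_v$.

The ratio $T_v=L/L_v$ is the conditional likelihood ratio of the edges at $v$, given $G-v$. It is an average over labellings of products over the pairs containing $v$. Hence $T_v\le M^{\deg v}(1-p)^{-n}$. Since $t\log^2t\le1+t^2$, a conditional change of measure gives
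$$\mathbb E\log^2T_v\le1+(1-p)^{-2n}\,\mathbb E_{\mathbb Q}M^{2\deg v}=O(1).$$
By the Efron–Stein inequality, $\operatorname{Var}(\log L)\le\sum_v\mathbb E\log^2T_v=O(n)$. So $\mathbb P(L\ge e^{\beta n})\to1$. Markov's inequality gives $\mathbb Q(L\ge e^{\beta n})\le e^{-\beta n}$. This proves detection.

**Step 5: weak recovery.** Let $\tau$ be a sample from the posterior law of $\sigma$ given $G$. Write $L_\sigma=\mathbb P(G\mid\sigma)/\mathbb Q(G)$. The triple $(G,\sigma,\tau)$ has law
$$\mathbb Q(G)\,\pi^{\otimes n}(\sigma)\,\pi^{\otimes n}(\tau)\,L_\sigma L_\tau/L .$$
For fixed $\sigma$ and $\tau$,
$$\begin{aligned}\mathbb E_{\mathbb Q}L_\sigma L_\tau&=\prod_{u<v}\Big(1+\frac p{1-p}(\psi(\sigma_u,\sigma_v)-1)(\psi(\tau_u,\tau_v)-1)\Big)\\&\le\exp\Big(\frac{dn}2\sum_{i,j,i',j'}R_{ij}R_{i'j'}(\psi(i,i')-1)(\psi(j,j')-1)+O(1)\Big).\end{aligned}$$
The last sum vanishes at $R_{ij}=\pi_i\pi_j$. So there is $\gamma>0$ such that the bound is $O(e^{\beta n/2})$ on the set $\mathcal A=\{\max_{ij}|R_{ij}-\pi_i\pi_j|\le2\gamma\}$. It follows that
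$$\mathbb P(\mathcal A)\le\mathbb P(L<e^{\beta n})+O(e^{-\beta n/2})\to0 .$$

Both $\sigma$ and $\tau$ have law $\pi^{\otimes n}$, so the row and column sums of $R$ converge to $\pi$. Hence, with probability tending to one, the matrix $A_{ij}=R_{ij}-R_{i\cdot}R_{\cdot j}$ has $\|A\|_{\max}\ge\gamma$.

The rows and columns of $A$ sum to zero, so the matrix $\frac1q(1+A_{ij}/\|A\|_{\max})$ is doubly stochastic. By Birkhoff's theorem it is an average of permutation matrices. Therefore
$$\operatorname{ov}(\sigma,\tau)\ge\frac{\sum_{ij}A_{ij}^2}{q\|A\|_{\max}}\ge\frac\gamma q .\qquad∎$$

## 4. The second-order recursion

From now on $d\le d_{\rm KS}$ and $\varepsilon\le1$. Constants $K$, and those implicit in $O(\cdot)$, depend only on $\pi$, $H$ and $\bar\ell$. They may change from line to line. Note that $\varepsilon\le Kx_k$ and $x_k\le K$.

### 4.1 Adding children one at a time

Fix $k\le\infty$, with the convention $\infty+1=\infty$. Give the children of the root independent uniform arrival times in $[0,1]$. Let $1+m(s)$ be the posterior density of the root label, given its own seed and the depth-$k$ observations in the subtrees of the children that have arrived by time $s$. Then $m(s)$ is a centred martingale, $m(0)=Y$ and $m(1)=m_{k+1}$.

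Suppose the observation in a child's subtree gives that child the posterior density $1+m'$. Given root label $i$, this observation has density $1+a(i)$ relative to its unconditional law, where $a=\Lambda m'$. Children arrive at rate $d$ whatever the root label.

By Bayes' rule, $m(s)$ is therefore a pure jump Markov process. In state $m$, marks $a$ arrive with intensity $dZ$ times the law of $\Lambda m_k$, where
$$y=\langle m,a\rangle,\qquad Z=1+y .$$
On an arrival, the posterior density becomes $(1+m)(1+a)/Z$. So $m$ jumps by $J/Z$, where
$$J=(1+m)(a-y)=a+b-ym,\qquad b=\Pi(ma).$$
Products of functions are pointwise. If $Z=0$ then $J=0$, and we set $J/Z=0$.

Since $J$ is linear in $a$ and $\mathbb Ea=0$, every $C^1$ function $f$ satisfies
$$\partial_s\mathbb Ef(m(s))=d\,\mathbb E\Big[Z\big\{f(m+J/Z)-f(m)-\langle\nabla f(m),J/Z\rangle\big\}\Big]. \tag{6}$$
On the right, $m=m(s)$ and $a\sim\Lambda m_k$ are **independent and centred**.

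The quantities $m$, $a$, $Z$ and $J/Z$ are bounded, so the integrand in (6) is bounded. On the set $|y|>\frac12$, both $|m|$ and $|a|$ are bounded below. Hence we may expand $1/Z$ in powers of $y$: a remainder bound $K|m|^i|a|^j$ that holds for $|y|\le\frac12$ holds everywhere, after increasing $K$. For the same reason,
$$Z|J/Z|^2\le K|a|^2. \tag{7}$$

### 4.2 Moment bounds

**Lemma 5.** For $p\in\{2,3,4,5\}$ and $s\in[0,1]$,
$$\mathbb E|m(s)|^p+d\,\mathbb E|a|^p\le K(x_k^{p/2}+\varepsilon).$$
In particular, $x_{k+1}\le Kx_k$.

*Proof.* Write $w_{k,p}=\mathbb E|m_k|^p$. For $p\ge1$, Jensen's inequality shows that $w_{k,p}$ and $\mathbb E|m(s)|^p$ are both at most $w_{k+1,p}$. Also $d\,\mathbb E|a|^p\le\ell^{p-2}w_{k,p}$. So it suffices to bound $w_{k+1,p}$.

For $p=2$, (6) and (7) give $x_{k+1}\le x_0+Kx_k\le Kx_k$.

Let $p\in\{3,4,5\}$, and choose $\eta>0$ with $(1+\eta)^2\bar\ell<1$. For any vectors $m$ and $\Delta$,
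$$|m+\Delta|^p-|m|^p-p|m|^{p-2}\langle m,\Delta\rangle\le(1+\eta)|\Delta|^p+K|m|^{p-2}|\Delta|^2 .$$
If $|m|/|\Delta|$ is small, the first term on the right suffices. Otherwise the second suffices, by Taylor's theorem. Similarly,
$$Z|J/Z|^p\le(1+\eta)|a|^p+K|m|^{p-2}|a|^2 .$$
If $|m|$ is small, this follows from $|J-a|\le K|m||a|$ and $|Z-1|\le K|m|$. Otherwise it follows from (7) and the boundedness of $J/Z$.

Insert these bounds in (6) with $f(m)=|m|^p$. Using (7) and $\mathbb E|Y|^p\le K\varepsilon$, we get
$$w_{k+1,p}\le K\varepsilon+(1+\eta)^2\bar\ell\,w_{k,p}+Kx_k\,w_{k+1,p-2}.$$
Since $w_{k,p}\le w_{k+1,p}$, the middle term can be absorbed:
$$w_{k+1,p}\le K(\varepsilon+x_kw_{k+1,p-2}).$$
We know that $w_{k+1,1}\le Kx_k^{1/2}$ and $w_{k+1,2}\le Kx_k$. The cases $p=3,4,5$ follow in turn. ∎

### 4.3 The recursion

Write $X\circ X'$ for the pointwise product of kernels. The gradient of $C$ on the space of all self-adjoint operators on $V$ is
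$$B(X)=\tfrac12\Pi(X\circ X)\Pi-X^2 .$$

**Lemma 6.** Let $S=d\Lambda Q_k\Lambda$ and $x=x_k$. Then
$$Q_{k+1}=\varepsilon H+S+B(S)+O(x^{5/2}+\varepsilon x). \tag{8}$$
Moreover, $Q(s):=\mathbb E\,m(s)\otimes m(s)=sS+O(x^2+\varepsilon)$.

*Proof.* Applying (6) to each entry of $m\otimes m$ gives
$$\partial_sQ(s)=d\,\mathbb E\big[(1-y)J\otimes J+O(|m|^2|a|^4)\big].$$
Split the polynomial $(1-y)J\otimes J$ into parts of degree $i$ in $m$ and degree $j$ in $a$. Always $j\ge2$.

Parts with $i=1$ have mean zero. By Lemma 5 and independence, parts with $i\ge2$ and $i+j\ge5$ contribute $O(x^{5/2}+\varepsilon x)$, and so does the remainder. What is left is
$$a\otimes a+b\otimes b-y(m\otimes a+a\otimes m).$$
Since $d\,\mathbb E\,a\otimes a=S$, we obtain
$$\partial_sQ(s)=S+\Pi(Q(s)\circ S)\Pi-Q(s)S-SQ(s)+O(x^{5/2}+\varepsilon x).$$
Both $S$ and $Q(s)$ are $O(x)$, and $Q(0)=\varepsilon H$. Hence $Q(s)=sS+O(x^2+\varepsilon)$. Substituting this on the right and integrating over $[0,1]$ gives (8). ∎

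## 5. Proof of Theorem 2

Normalize $|H|=1$, and put $c_0=C(H)>0$. By Proposition 4 it suffices to prove escape, with constants depending only on $\pi$, $H$ and $\bar\ell$. In this section and the next, write
$$d=(1-\delta)d_{\rm KS},\qquad0\le\delta\le\varepsilon^{3/4}.$$

We first choose a small constant $\xi>0$, and then choose $\varepsilon_0$ small in terms of $\xi$. The constants $K$ do not depend on either choice. Let
$$N=\inf\{k:x_k>\xi\}\in\{1,2,\dots,\infty\}.$$
By Lemma 5, $x_k\le K\xi$ for all finite $k\le N$.

**Step 1: reduction to $\mathcal E$.** Work in an orthonormal eigenbasis of $\Lambda$, with eigenvalues $\lambda_\alpha$. The map $X\mapsto\Lambda X\Lambda$ multiplies the $(\alpha,\beta)$ entry by $\lambda_\alpha\lambda_\beta$. Let $P_\pm$ be the spectral projections of $\Lambda$ for $\pm\ell$; one of them may be zero. The orthogonal projection of $Q_k$ onto $\mathcal E$ is
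$$X_k=P_+Q_kP_++P_-Q_kP_- .$$
The operators $X_k$ are positive semidefinite and increasing. So $r_k:=|X_k|$ is nondecreasing. Also $X_0=\varepsilon H$, so $r_k\ge\varepsilon$.

The difference $Q_{k+1}-Q_k$ is positive semidefinite, and $\operatorname{tr}S\le x_k$. Taking traces in (8) therefore gives
$$|Q_{k+1}-Q_k|\le x_{k+1}-x_k\le K(x_k^2+\varepsilon).$$
Using (8) again, $Q_k-d\Lambda Q_k\Lambda=O(x_k^2+\varepsilon)$. On the entries orthogonal to $\mathcal E$ we have $1-d\lambda_\alpha\lambda_\beta\ge1-\bar\ell$. Hence $|Q_k-X_k|\le K(x_k^2+\varepsilon)$.

In particular $x_k\le K(r_k+x_k^2)$. For small $\xi$ and all finite $k\le N$, we conclude that
$$r_k\le x_k\le Kr_k,\qquad|Q_k-X_k|\le K(r_k^2+\varepsilon). \tag{9}$$

The projection of $S$ onto $\mathcal E$ is exactly $(1-\delta)X_k$. By (9),
$$B(S)=B(X_k)+O(r_k^3+\varepsilon r_k+\delta r_k^2),$$
and $\delta\le r_k^{3/4}$. Projecting (8) onto $\mathcal E$ now gives, for $k<N$,
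$$X_{k+1}=(1-\delta)X_k+\varepsilon H+\nabla C(X_k)+e_k,\qquad|e_k|\le K(r_k^{5/2}+\varepsilon r_k). \tag{10}$$
Here $\nabla C$ is the gradient of $C$ restricted to $\mathcal E$.

**Step 2: control of the direction.** We must prevent $X_k$ from turning towards a direction in which $C$ is not positive. Put $\theta_k=X_k/r_k$ and
$$W_k=C(\theta_k)-\frac{\varepsilon\,(1-\langle H,\theta_k\rangle)}{r_k^2},\qquad\text{so that }W_0=c_0 .$$
Fix $k<N$. Drop the index $k$, and use primes for $k+1$. Put $g=\varepsilon H+r^2\nabla C(\theta)$ and $z=|\theta'-\theta|$. Then (10) reads
$$r'\theta'=(1-\delta)r\theta+g+e. \tag{11}$$
Since $\theta$ and $\theta'$ are unit vectors,
$$\langle g+e,\theta'-\theta\rangle=\tfrac12\big(r'+(1-\delta)r\big)z^2\ge\tfrac12rz^2 .$$
Now use $r'\ge r$, $\langle H,\theta'\rangle\le1$, and Taylor's theorem for $C$ on the unit ball. Since $r\le\xi$ is small,
$$W'-W\ge\frac{\langle g,\theta'-\theta\rangle}{r^2}-Kz^2\ge\frac{z^2}{4r}-\frac{|e|z}{r^2}\ge-\frac{|e|^2}{r^3}.$$
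By the bound on $e$ in (10), and since $r\ge\varepsilon$,
$$W'-W\ge-K(r^2+\varepsilon). \tag{12}$$

**Step 3: growth.** Suppose that $W\ge c_0/2$. Euler's identity $\langle\nabla C(\theta),\theta\rangle=3C(\theta)$ gives
$$\langle g,\theta\rangle=3r^2W+\varepsilon+2\varepsilon(1-\langle H,\theta\rangle)\ge c_0r^2+\varepsilon .$$
Taking the inner product of (11) with $\theta$, we get
$$r'-r\ge c_0r^2+\varepsilon-\delta r-|e| .$$
Here $\delta r\le\varepsilon^{1/4}(r^2+\varepsilon)$ and $|e|\le K\xi^{1/2}(r^2+\varepsilon)$. So, for small $\xi$ and $\varepsilon_0$,
$$r'-r\ge c_1(r^2+\varepsilon),\qquad c_1=\tfrac12\min(c_0,1). \tag{13}$$
Together, (12) and (13) give $W'-W\ge-K(r'-r)$.

Since $r_k\le K\xi$, induction on $k$ now shows that, for small $\xi$,
$$W_k\ge c_0-K(r_k-r_0)\ge c_0/2\qquad\text{for all finite }k\le N .$$
So (13) holds for every $k<N$. Each such step increases $r_k$ by at least $c_1\varepsilon$, and therefore $N$ is finite.

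**Step 4: conclusion.** By (9), $\xi/K\le r_N\le K\xi$. Since $|\lambda_\alpha\lambda_\beta|\le\ell^2$,
$$d_{\rm KS}\operatorname{tr}(\Lambda Q_N\Lambda Q_N)\ge|X_N|^2-|Q_N-X_N|^2\ge r_N^2-K(r_N^2+\varepsilon)^2\ge\tfrac12r_N^2 .$$
The last inequality holds when $\xi$, and then $\varepsilon_0$, are small enough. This proves (2) with $c=\xi^2/K$, which is independent of $\varepsilon$. ∎

## 6. Proof of Theorem 1(b)

For four equal communities $C(I)=0$, so we need the next order. The coefficient obtained below agrees with the one found without seeds in [RSZ, MSS1]. We derive it with seeds. In this section, the constants in $O(\cdot)$ are absolute for $\lambda\in[-\frac13,0)$.

Take $H=I$, and use the seed that reveals the label with probability $\varepsilon$. Take $k=\infty$ in Section 4, so that $m(1)=m_\infty$ and $a\sim\lambda m_\infty$.

Identify the labels with $\{\pm1\}^2$. The three nontrivial characters form an orthonormal basis of $V$, and subscripts $1,2,3$ now denote coordinates in this basis. We have $b_1=m_2a_3+m_3a_2$, and cyclically. Hence
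$$\langle a,b\rangle=2\sum_{\rm cyc}m_1a_2a_3,\qquad\langle m,b\rangle=2\sum_{\rm cyc}a_1m_2m_3 .$$

By symmetry of the labels, the laws of $m(s)$ and $a$ are invariant under permuting the coordinates and under changing two signs. So their covariance matrices are scalar. Their only possibly nonzero third moment is that of the product of all three coordinates. Put
$$v(s)=\mathbb Em_1(s)^2,\qquad t(s)=\mathbb Em_1(s)m_2(s)m_3(s),\qquad h(s)=\mathbb E|m(s)|^4 .$$
Write $v,t,h$ for the values at $s=1$. Then $v\ge v(0)=\varepsilon$, and $t(0),h(0)=O(\varepsilon)$.

Let $\omega=v^{5/2}+\varepsilon$. Young's inequality gives $\delta v\le\varepsilon+v^4$. Also $|t|,h=O(v)$. Hence
$$\begin{aligned}A_2&:=d\,\mathbb Ea_1^2=(1-\delta)v=v+O(\omega),\\A_3&:=d\,\mathbb Ea_1a_2a_3=\lambda t+O(\omega),\\A_4&:=d\,\mathbb E|a|^4=\lambda^2h+O(\omega).\end{aligned}$$
By Lemma 6, $v(s)=sv+O(v^2+\varepsilon)$.

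**Third and fourth moments.** Expand the integrand of (6) by bidegree $(i,j)$ in $(m,a)$; always $j\ge2$. Parts with $i=1$ have mean zero. By Lemma 5, parts and remainders with $i+j\ge5$ contribute $O(\omega)$. The remaining parts are
$$a_1a_2a_3+\sum_{\rm cyc}m_1(a_2b_3+a_3b_2)\quad\text{for }f=m_1m_2m_3,$$
$$|a|^4+4y^2+2|m|^2|a|^2\quad\text{for }f=|m|^4 .$$
Therefore
$$\partial_st(s)=A_3+6v(s)A_2+O(\omega),\qquad\partial_sh(s)=A_4+30v(s)A_2+O(\omega).$$
Integrating,
$$t(s)=\lambda ts+3s^2v^2+O(\omega),\qquad h(s)=\lambda^2hs+15s^2v^2+O(\omega). \tag{14}$$
Setting $s=1$ gives
$$t=\frac{3v^2}{1-\lambda}+O(\omega),\qquad h=\frac{15v^2}{1-\lambda^2}+O(\omega). \tag{15}$$

**Second moment.** For $f=|m|^2$, the integrand of (6) is $|J|^2(1-y+y^2)+O(|m|^3|a|^5)$, where
$$|J|^2=|a|^2+2\langle a,b\rangle+(|b|^2-2y^2)-2y\langle m,b\rangle+y^2|m|^2 .$$
Parts with $i=1$ have mean zero. By Lemma 5, parts and remainders with $i,j\ge2$ and $i+j\ge7$ contribute $O(v\omega)$. All the other parts are listed below.

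| Bidegree | Part | $d\times$ expectation |
|---|---|---|
| $(0,2)$ | $\lvert a\rvert^2$ | $3A_2$ |
| $(2,2)$ | $\lvert b\rvert^2-2y^2$ | $0$ |
| $(3,2)$ | $-2y\langle m,b\rangle$ | $-12\,t(s)A_2$ |
| $(4,2)$ | $y^2\lvert m\rvert^2$ | $h(s)A_2$ |
| $(2,3)$ | $-2y\langle a,b\rangle$ | $-12\,v(s)A_3$ |
| $(3,3)$ | $-y(\lvert b\rvert^2-2y^2)$ | a constant times $t(s)A_3$ |
| $(2,4)$ | $y^2\lvert a\rvert^2$ | $v(s)A_4$ |

By (14) and (15), the $(3,3)$ entry is $O((v^2+\varepsilon)^2)=O(v\omega)$. Integrate over $s\in[0,1]$, using (14) and the exact value $A_2=(1-\delta)v$ in the first row:
$$3v-3\varepsilon=3(1-\delta)v-7v^3-12\lambda tv+\lambda^2hv+O(v\omega).$$
By (15), this becomes
$$3\delta v=3\varepsilon+\kappa(\lambda)v^3+O(v^{7/2}+\varepsilon v), \tag{16}$$
where
$$\kappa(\lambda)=-7-\frac{36\lambda}{1-\lambda}+\frac{15\lambda^2}{1-\lambda^2}=-\frac{14\lambda^2+36\lambda+7}{1-\lambda^2}.$$

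The roots of the numerator are $(-18\pm\sqrt{226})/14$. So there is $\kappa_0>0$ with $\kappa\ge\kappa_0$ on $[-\frac13,-\lambda_0]$. By (16) and the weighted AM–GM inequality, there are $v_0,c'>0$, depending only on $\lambda_0$, such that $v\le v_0$ implies
$$3\delta v\ge\varepsilon+\tfrac12\kappa_0v^3\ge c'\varepsilon^{2/3}v .$$
For small $\varepsilon$ this contradicts $\delta\le\varepsilon^{3/4}$. Hence $v>v_0$.

As $k\to\infty$, we have $d_{\rm KS}\operatorname{tr}(\Lambda Q_k\Lambda Q_k)\to3v^2$. So (2) holds for some finite $k$, with $c=v_0^2$. The model therefore escapes, with constants depending only on $\lambda_0$. Proposition 4 completes the proof. ∎
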